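\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bu}{\mathbf u}
\newcommand{\bz}{\mathbf z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Radiative Relaxation of the Nelson Polaron:\\ Adiabatic Klein--Gordon Dynamics for All Times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the translation-invariant, massless, renormalized Nelson model in the strong-coupling limit $\ve\to0$. Brooks and Mitrouskas showed that its dynamics follows the adiabatic Klein--Gordon (aKG) equation for times of order $\ve^{-2}$. We remove the restriction on time in a fixed energy window above the Pekar minimum. First, we prove that every aKG solution in this window converges in energy norm to a travelling Pekar soliton plus a free wave. No spectral assumption is made: we show that the linearized operator has no positive embedded eigenvalue. Second, we prove that the quantum dynamics converges to the aKG dynamics uniformly on the whole time axis. The convergence holds for the polaron as seen from the particle, for the emitted radiation, and for the mean velocity. The main quantum ingredient is a maximal velocity estimate that is uniform in $\ve$, although the bare particle is faster than the bosons by a factor of order $\ve^{-2}$.
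\end{abstract}

\tableofcontents

\section{Introduction}

A particle that is strongly coupled to a boson field creates a potential well and becomes trapped in it. The resulting polaron contains so many bosons that the well behaves like a classical field. If the bosons are massless, a well out of equilibrium should radiate its excess energy and settle into uniform motion. We prove that this happens in the renormalized Nelson model, and that the outcome is the one predicted by the classical field equation.

That equation is the adiabatic Klein--Gordon (aKG) equation of Brooks and Mitrouskas \cite{BM}. They derived it from the Nelson model on bounded intervals of macroscopic time, and showed that its solutions are global near the minimizers of the energy. This leaves two questions: what the solutions do as $t\to\infty$, and whether they still describe the quantum system at such times. We answer both in an energy window above the minimum that does not depend on $\ve$.

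We first introduce the two models.

\subsection{The renormalized Nelson Hamiltonian}

The classical phase space is the real Hilbert space $\mathcal Z=\dot H^1(\R^3)\times L^2(\R^3)$. Its elements are written $z=(u,\dot u)$, with $\|z\|^2=\|\nabla u\|_2^2+\|\dot u\|_2^2$. We denote the free wave group by $S(t)$. With $c_0=(2(2\pi)^3)^{-1/2}$, the amplitude $\varphi_z$ is defined by
\begin{equation}\label{eq:ampl}
u(y)=2c_0\Re\int e^{iky}|k|^{-1/2}\varphi_z(k)\,dk,\qquad
\dot u(y)=2c_0\Im\int e^{iky}|k|^{1/2}\varphi_z(k)\,dk .
\end{equation}
Thus $\frac12\|z\|^2=\int|k||\varphi_z|^2$. A subscript $K$ on a field restricts it to the modes $|k|\le K$.

The quantum system lives on $L^2(\R^3_x)\otimes\mathcal F$, where $\mathcal F$ is the bosonic Fock space over $L^2(\R^3_k)$. Replacing $\varphi_z(k)$ by $\ve a_k$ in \eqref{eq:ampl} gives the quantum field $\bz=(\bu,\dot\bu)$. We set $p=-i\nabla_x$ and
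\[
\F=\ve^2\!\int|k|a_k^*a_k\,dk,\qquad \mathbb P_f=\ve^2\!\int k\,a_k^*a_k\,dk,\qquad \mathbb P=\ve^2p+\mathbb P_f .
\]
The renormalized Nelson Hamiltonian is the resolvent limit \cite{Ne,GW}
\[
H=\lim_{\Lambda\to\infty}\big(p^2+\bu_\Lambda(x)+\F+4\pi c_0^2\ve^2\ln\Lambda\big).
\]
It commutes with the total momentum $\mathbb P$. Up to a dilation and a constant factor in $\ve$, it is the operator of \cite{BM}. We use macroscopic time throughout:
\[
\Psi_t=e^{-itH/\ve^2}\Psi .
\]
We write $\la A\ra_\Psi=\la\Psi,A\Psi\ra$, in the sense of forms. The energy of the fluctuations around $z\in\mathcal Z$ is the non-negative form
\[
\F_z=\int|k|\,(\ve a_k-\varphi_z(k))^*(\ve a_k-\varphi_z(k))\,dk=\F-\la z,\bz\ra+\tfrac12\|z\|^2 .
\]

\subsection{The aKG equation and its travelling waves}

Let $h_u=p^2+u$ and $e(u)=\inf\operatorname{spec}h_u$. If $e(u)<0$, let $\psi_u>0$ be the normalized ground state and $\rho_u=\psi_u^2$. In position space the aKG equation is
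\begin{equation}\label{eq:aKG}\tag{aKG}
\partial_t^2u-\Delta u=-\rho_u .
\end{equation}
Its energy and momentum are
\[
E(z)=\tfrac12\|z\|^2+e(u),\qquad \mathcal P(z)=-\int\dot u\,\nabla u .
\]
The minimum $E_*<0$ of $E$ is the Pekar energy. It is attained at $z_*=(u_*,0)$, with $u_*$ radial, and at the translates of $z_*$. For $|v|<1$ and normalized $\psi\in H^1$ we put
\[
\mathcal E_v(\psi,u)=\la\psi,h_u\psi\ra+\tfrac12\|u\|_v^2,\qquad \|u\|_v^2=\|\nabla u\|_2^2-\|v\cdot\nabla u\|_2^2,\qquad E_v=\inf\mathcal E_v .
\]

\begin{lemma}\label{lem:tw}
There are $v_0\in(0,\frac1{10})$ and a smooth even map $v\mapsto u_v\in\dot H^1$, $|v|\le v_0$, equal to $u_*$ at $v=0$, with the following property. Up to translations and phases, every minimizing sequence of $\mathcal E_v$ converges to $(\psi_{u_v},u_v)$ in $H^1\times\dot H^1$.
\end{lemma}

This is a version of Ricaud's theorem on weakly anisotropic polarons \cite{Ri}. A proof is in Section~\ref{sec:aux}. We abbreviate $\psi_v=\psi_{u_v}$, $\rho_v=\psi_v^2$ and $z_v=(u_v,-v\cdot\nabla u_v)$. The \emph{Pekar soliton} $z_v(\cdot-vt)$ solves \eqref{eq:aKG}, and $E(z_v)-v\cdot\mathcal P(z_v)=E_v$.

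\section{Main results}

\subsection{Asymptotic stability}

Our first result determines the long-time behavior of all solutions of low energy.

\begin{theorem}\label{thm:cl}
There is $\delta>0$ such that the following holds. If $z(0)\in\mathcal Z$ and $E(z(0))<E_*+\delta$, then the solution $z(t)$ of \eqref{eq:aKG} is global. Moreover, there are velocities $|v_\pm|\le v_0$, fields $z_\pm\in\mathcal Z$ and $C^1$ paths $q_\pm$ such that, as $t\to\pm\infty$,
\begin{equation}\label{eq:res}
\big\|z(t)-z_{v_\pm}(\cdot-q_\pm(t))-S(t)z_\pm\big\|\to0,\qquad \dot q_\pm(t)\to v_\pm .
\end{equation}
These satisfy
\begin{equation}\label{eq:balance}
E(z(0))=E(z_{v_\pm})+\tfrac12\|z_\pm\|^2,\qquad \mathcal P(z(0))=\mathcal P(z_{v_\pm})+\mathcal P(z_\pm).
\end{equation}
\end{theorem}

No symmetry, decay or additional regularity of the data is assumed.

\subsection{Approximation uniformly in time}

We call a family of normalized states $\Psi=\Psi^\ve$ in the form domain of $H$ \emph{prepared at} $z\in\mathcal Z$ if
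\begin{equation}\label{eq:prep}
\la\F_z\ra_\Psi\to0\qquad\text{and}\qquad\la H\ra_\Psi\to E(z)\qquad(\ve\to0).
\end{equation}
Let $\mathcal D\subset\mathcal Z$ be the dense set of all $f$ with $\varphi_f\in C_c^\infty(\R^3\setminus\{0\})$. For $a\in\R^3$, $f\in\mathcal D$ and real $g$ with $\widehat g\in C_c^\infty$, consider the observables
\begin{equation}\label{eq:obs}
\mathcal O^{\rm pol}(z)=e^{ia\cdot p}\,e^{i(g*u)(x)},\qquad
\mathcal O^{\rm rad}_t(z)=e^{i\la S(t)f,z\ra},\qquad
\mathcal O^{\rm vel}_t=e^{ia\cdot x/(1+|t|)} .
\end{equation}
The first probes the momentum of the particle and the field around it. The second probes the radiation, and the third the mean velocity.

\begin{theorem}\label{thm:qu}
There is $\delta>0$ such that the following holds. Let $z(t)=(u(t),\dot u(t))$ solve \eqref{eq:aKG} with $E(z(0))<E_*+\delta$, and let $\Psi$ be prepared at $z(0)$. Then for each observable $\mathcal O_t$ in \eqref{eq:obs},
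\begin{equation}\label{eq:main}
\lim_{\ve\to0}\ \sup_{t\in\R}\Big|\la\Psi_t,\mathcal O_t(\bz)\Psi_t\ra-\la\psi_{u(t)},\mathcal O_t(z(t))\psi_{u(t)}\ra\Big|=0 .
\end{equation}
Prepared states exist for every such $z(0)$. If $\varphi_{z(0)}\in L^2$, then \eqref{eq:main} also holds for the product states $\psi_{u(0)}\otimes W(\ve^{-1}\varphi_{z(0)})\Omega$ of \cite{BM}, where $W$ is the Weyl operator and $\Omega$ the vacuum.
\end{theorem}

Together, the two theorems show that the quantum polaron relaxes, however the limits $\ve\to0$ and $t\to\infty$ are coupled.

\begin{corollary}\label{cor}
In the setting of Theorem~\ref{thm:qu}, let $\ve\to0$ and $t\to+\infty$ at arbitrary relative speed. Then, in the state $\Psi_t$,
\[
x/t\to v_+\quad\text{and}\quad\la S(t)f,\bz\ra\to\la f,z_+\ra\quad\text{in probability},
\]
and $\la\mathcal O^{\rm pol}(\bz)\ra_{\Psi_t}\to\la\psi_{v_+},\mathcal O^{\rm pol}(z_{v_+})\psi_{v_+}\ra$.
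\end{corollary}

The proof also gives relaxation in energy. Once the classical radiation is subtracted, the state approaches the bottom of the spectrum of $H-v_+\cdot\mathbb P$; see \eqref{eq:excess}.

Three limitations should be noted. The number $\delta$ is not explicit, and we obtain no rate in $\ve$. Also, the absolute position is controlled only on the scale $1+|t|$. One does not expect control on the scale $1$ for all times, because the wave packet of the polaron should spread.

\subsection{Comparison with the literature}

\noindent\textit{Strong-coupling dynamics.}
The closest work is \cite{BM}. It gives a norm approximation, including quantum fluctuations, for $|t|\le T$ with $T$ fixed. For the Fr\"ohlich polaron, the corresponding theory was developed in \cite{FS,FG,LRSS,LMRSS}, and \cite{FRS} extended it to longer times near the minimizers. All of these error bounds deteriorate with time. Theorem~\ref{thm:qu} concerns observables rather than the norm, and it holds for all times.\medskip

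\noindent\textit{Soliton asymptotics.}
For a rigid classical charge coupled to the wave equation, convergence to solitons was proved in \cite{KS,IKV}. These works assume a Wiener condition on the charge distribution, which forces oscillations to radiate. In \eqref{eq:aKG} the charge is deformable and is determined by the equation, so the corresponding property cannot be imposed. We prove it in Proposition~\ref{prop:emb}. Zero frequency is covered by Lenzmann's non-degeneracy theorem \cite{Le}.\medskip

\noindent\textit{Scattering and semiclassical limits.}
Infraparticle states of the massless Nelson model were constructed in \cite{Pi,BDG}, and Compton scattering was studied in \cite{FGS}. These results concern small coupling and a slow bare particle. The semiclassical limit of asymptotic fields was obtained in \cite{AFO}, for the Yukawa model with an ultraviolet cutoff in a mean-field regime. The idea of combining a finite-time limit with scattering appears in \cite{Sm} for the passage from Hartree to Vlasov.\medskip

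\noindent\textit{Methods.}
We use the commutator of Lieb and Yamazaki \cite{LY} and the reduction to finitely many modes of Lieb and Thomas \cite{LT}. We also use modulated energies \cite{Br}, Agmon weights \cite{Ag} and propagation observables \cite{SS}. Locating a polaron by means of its field is a theme of \cite{BS}.

\subsection{Outline of the paper}

Section~\ref{sec:aux} collects facts on the Pekar problem and the dressed Hamiltonian. Section~\ref{sec:spec} excludes embedded eigenvalues, and Section~\ref{sec:stab} proves Theorem~\ref{thm:cl}. Section~\ref{sec:fin} gives a self-contained derivation of aKG on bounded time intervals, for all prepared states. Section~\ref{sec:prop} proves the maximal velocity estimate, which prevents the particle from catching up with the radiation. Section~\ref{sec:end} combines these results to prove Theorem~\ref{thm:qu}. We treat $t\ge0$ only, since negative times are handled in the same way.

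\section{Auxiliary estimates}\label{sec:aux}

\subsection{The Pekar problem}

We use the following known facts.
\begin{itemize}
\item[(P1)] The functional $\|\nabla\psi\|_2^2-\frac12\la|\psi|^2,(-\Delta)^{-1}|\psi|^2\ra$ has a normalized minimizer $\psi_*$, unique up to translations and phases. It is smooth, positive, radial and strictly decreasing \cite{Li}. Minimizing sequences converge to it in $H^1$ up to these symmetries \cite{Lions}.
\item[(P2)] Let $\rho_*=\psi_*^2$ and $u_*=\Delta^{-1}\rho_*$. The kernel of $L_+=h_{u_*}-e(u_*)-2\psi_*(-\Delta)^{-1}\psi_*$ is spanned by the three functions $\partial_j\psi_*$ \cite{Le}.
\end{itemize}
By scaling, $e(u_*)=3E_*$.

Fix a small $\beta>0$ and define
\[
X=\{w:e^{-\beta\la y\ra}w\in L^2\},\qquad Y^s=\{\sigma:e^{\beta\la y\ra}\sigma\in H^s\}.
\]
Let $R_u$ be the inverse of $h_u-e(u)$ on $\psi_u^\perp$, extended by zero. Apply analytic perturbation theory to $h_u$ and to $e^{\beta\la y\ra}h_ue^{-\beta\la y\ra}$. It shows that $e(u)$, $\psi_u\in Y^2$ and $R_u:L^2\to H^2$ depend smoothly on $u$ in an $(L^2+L^6)$-neighborhood of $u_*$. The derivative of $e$ is $\rho_u$, and the derivative of $\rho_u$ is $-M_u$, where
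\[
M_u=2\psi_uR_u\psi_u:X\to Y^2 .
\]
This operator is also smooth in $u$. We write $M=M_{u_*}$. Translation invariance gives $M\nabla u_*=-\nabla\rho_*$.

\begin{lemma}\label{lem:ker}
The kernel of $-\Delta-M$ in $\dot H^1$ is spanned by the functions $\partial_ju_*$.
\end{lemma}

\begin{proof}
If $-\Delta w=Mw$, then $\chi=-R_{u_*}\psi_*w$ satisfies $\chi\perp\psi_*$ and $L_+\chi=c\psi_*$ for some $c$. The function $\phi=2\psi_*+y\cdot\nabla\psi_*$ obeys $L_+\phi=2e(u_*)\psi_*$ and $\la\phi,\psi_*\ra=\frac12$. Pairing with $\phi$ gives $c=0$. Now use (P2) and $w=\Delta^{-1}(2\psi_*\chi)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tw}]
For $v=0$, complete the square in $u$ and use (P1). Since $|\la\psi,u\psi\ra|\le C\|\nabla u\|_2\|\nabla\psi\|_2^{1/2}$, the sublevel sets of $\mathcal E_v$ are bounded uniformly in $|v|\le\frac12$. For small $v$, near-minimizers of $\mathcal E_v$ are therefore near-minimizers of $\mathcal E_0$.

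The matrix $\la\partial_iu_*,\partial_j\rho_*\ra=-\frac13\|\rho_*\|_2^2\delta_{ij}$ is invertible. After a translation, the field of a near-minimizer thus lies in a small ball around $u_*$ in
\[
\Sigma=\{u\in\dot H^1:\la u,\nabla\rho_*\ra=0\}.
\]
At $(v,u)=(0,u_*)$, the Hessian of $e(u)+\frac12\|u\|_v^2$ is $-\Delta-M\ge0$. It is the identity minus a compact operator on $\dot H^1$, so it is coercive on $\Sigma$ by Lemma~\ref{lem:ker}. Hence this functional is uniformly convex on the ball. By the implicit function theorem it has a critical point $u_v\in\Sigma$ there, smooth in $v$. By uniqueness, $u_v$ is even in $v$. Convexity gives convergence of the fields, and the spectral gap gives convergence of the wave functions.
\end{proof}

Near the translates of $u_*$, the map $u\mapsto\rho_u$ is Lipschitz from $\dot H^1$ to $L^2$. So \eqref{eq:aKG} is locally well-posed there. The identities $\frac d{dt}e(u)=\la\rho_u,\dot u\ra$ and $\la\rho_u,\nabla u\ra=0$ show that $E$ and $\mathcal P$ are conserved. By Lemma~\ref{lem:tw} with $v=0$, a solution with $E<E_*+\delta$ stays as close as we wish to the translates of $z_*$ if $\delta$ is small. It is then global, as in \cite[Lemma 1.3]{BM}.

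\subsection{The dressed Hamiltonian}

From now on $K$ is large and $\ve^2K\le1$. Constants $C,c>0$ do not depend on $K$ or $\ve$ unless indicated. In the quantum sections, $o(1)$ denotes a quantity with $\lim_{K\to\infty}\limsup_{\ve\to0}|o(1)|=0$.

Let $f,z\in\mathcal Z$ with $f=f_K$. The commutation relations give
\begin{equation}\label{eq:B}
\|\la f,\bz-z\ra\Phi\|\le\sqrt2\,\|f\|\,\tn{\Phi}_z,\qquad \tn\Phi_z^2:=\la\F_z+\ve^2K\ra_\Phi .
\end{equation}
Let $w=\bu_K-u_K$ and $n\le K$. Write $w=w_n+\operatorname{div}\vec w$, where $\vec w=\nabla\Delta^{-1}(w-w_n)$. Applying \eqref{eq:B} for each fixed $x$ gives the Lieb--Yamazaki decomposition
\begin{equation}\label{eq:LY}
\begin{gathered}
w(x)=w_n(x)+i\textstyle\sum_j[p_j,\vec w_j(x)],\\
\|w_n(x)\Phi\|\le Cn^{1/2}\tn\Phi_z,\qquad\|\vec w(x)\Phi\|\le Cn^{-1/2}\tn\Phi_z .
\end{gathered}
\end{equation}

Let $\mathcal Q$ be the form domain of $p^2+\F$, with $\|\Phi\|_{\mathcal Q}^2=\la1+p^2+\F\ra_\Phi$. Put $B=c_0e^{-ikx}|k|^{-5/2}\mathbf 1_{|k|\ge K}$ and $U_K=\exp(\ve a^*(B)-\ve a(B))$. Nelson's dressing identity, in the form given in \cite[Lemma 4.1]{BM} after \cite{GW}, states that $U_KHU_K^*$ has form domain $\mathcal Q$ and
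\begin{align}
U_KHU_K^*&=p^2+\bu_K(x)+\F+\mathcal R_K,\label{eq:dress}\\
\mathcal R_K&=2\ve\big(a^*(kB)\cdot p+p\cdot a(kB)\big)+\ve^2\big(2a^*(kB)a(kB)+a^*(kB)^2+a(kB)^2\big)\notag\\
&\quad+4\pi c_0^2\ve^2\ln K-\ve^3\big(a^*(|k|B)+a(|k|B)\big)+\ve^4\||k|^{1/2}B\|_2^2 .\notag
\end{align}
The standard bounds on creation and annihilation operators \cite[Lemmas 3.1 and 3.4]{BM} give
\begin{equation}\label{eq:R}
|\la\Phi',\mathcal R_K\Phi\ra|\le C(K^{-1/2}+\ve^2\ln K)\|\Phi'\|_{\mathcal Q}\|\Phi\|_{\mathcal Q},\qquad \|(U_K-1)\Phi\|\le CK^{-1}\|\Phi\|_{\mathcal Q}.
\end{equation}
By \eqref{eq:LY} with a large fixed $n$,
\begin{equation}\label{eq:apriori}
\tfrac12(p^2+\F)-C\le U_KHU_K^*\le\tfrac32(p^2+\F)+C .
\end{equation}
The operator $U_K$ commutes with $x$, $\mathbb P$ and $\bz_K$. It shifts $\ve a_k$ by $\ve^2B$, so it changes $\|\F_z^{1/2}\Phi\|$ by at most $C\ve^2\|\Phi\|$.

The Weyl operators $e^{i\la f,\bz\ra}$ with $f=f_K$ preserve $\mathcal Q$ and commute with $\mathcal R_K$. Their Heisenberg equations therefore hold for states in the form domain. Expanding in $f$ gives those for the linear and quadratic field observables used below.

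\subsection{Reduction to classical fields}

We represent $\mathcal F$ as $L^2(d\mu)$ with a Gaussian measure $\mu$, so that $\bu$ acts by multiplication. We set $L=\ve^{-1/4}$.

\begin{lemma}\label{lem:red}
Fix $|v|\le v_0$, $a\in\R^3$, a lattice $\mathbb L\subset\R^3$, a real $g$ with $\widehat g\in C_c^\infty$, and $K$ with $g=g_K$. For every normalized $\Phi\in\mathcal Q$ there is a random pair $(\psi,\tilde u)\in H^1\times\dot H^1$, with $\|\psi\|_2=1$, such that
\begin{align*}
\mathbb E\|\nabla\psi\|_2^2&=\la p^2\ra_\Phi,&\mathbb E\la\psi,\tilde u\psi\ra&=\la\bu_K(x)\ra_\Phi,\\
\mathbb E\tfrac12\|\tilde u\|_v^2&\le\la\F-v\cdot\mathbb P_f\ra_\Phi,&\mathbb E\la\psi,\mathcal O^{\rm pol}(\tilde u)\psi\ra&=\la\mathcal O^{\rm pol}(\bu)\ra_\Phi,
\end{align*}
each up to an error $C_KL^{-1}\|\Phi\|_{\mathcal Q}^2$. Furthermore, let $d(x,b)$ depend only on $x$ and on the values $b(y)$ with $y\in\mathbb L$, $|y-x|\le10L$. If $\Phi$ vanishes where $d(x,g*\bu)=0$, then almost surely $\psi$ vanishes where $d(x,g*\tilde u)=0$.
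\end{lemma}

\begin{proof}
Choose $\theta_n(x)$ supported in balls of radius $2L$, with $\sum\theta_n^2=1$ and $\sum|\nabla\theta_n|^2\le CL^{-2}$. For each $n$ consider the following functionals of $u$:
\begin{itemize}
\item $u_K(y)$ and $g*u(y)$, for $y$ in an $L^{-1}$-net of $\operatorname{supp}\theta_n$;
\item $g*u(y)$, for $y\in\mathbb L$ within distance $10L$ of $\operatorname{supp}\theta_n$.
\end{itemize}
Let $\mathcal V_n$ be the span of their representatives for the inner product $\la\cdot,\cdot\ra_v$. It has dimension at most $CL^6$, and its elements have modes $|k|\le K$. Let $(e_j)$ be an orthonormal basis of $\mathcal V_n$.

Draw $(n,u)$ with probability $\|\theta_n\Phi(\cdot,u)\|_2^2\,d\mu(u)$. Let $\psi$ be $\theta_n\Phi(\cdot,u)$, normalized, and let $\tilde u=\sum_j\la e_j,u\ra_ve_j$. The listed functionals agree on $u$ and $\tilde u$, which gives the last assertion.

The first relation is the IMS formula. For $x\in\operatorname{supp}\theta_n$, the functionals $(u_K-\tilde u)(x)$ and $g*(u-\tilde u)(x)$ have norm at most $C_K/L$. Also $\|\sum\theta_ne^{ia\cdot p}\theta_n-e^{ia\cdot p}\|\le C/L$. So \eqref{eq:B} gives the second and fourth relations.

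For the third, let $\omega_v=|k|-v\cdot k$. Then $\|\omega_v^{1/2}\varphi_z\|_2^2=\frac12\|u\|_v^2+\frac12\|\dot u+v\cdot\nabla u\|_2^2$. Hence
\[
\tfrac12\la e_j,\bu\ra_v^2=(\Re A(f_j))^2,\qquad A(f)=\ve a(\omega_v^{1/2}f),
\]
where the $f_j$ are supported in $|k|\le K$ and are orthonormal for $\Re\la\cdot,\cdot\ra$. Complete them to a real orthonormal basis of their complex span. The sum of $(\Re A(f))^2$ over such a basis is independent of the basis. It equals the sum of $A^*A+\frac12[A,A^*]$ over a complex orthonormal basis, which is at most $\F-v\cdot\mathbb P_f+C\ve^2KL^6$.
\end{proof}

\begin{corollary}\label{cor:static}
Let $|v|\le v_0$.
\begin{itemize}
\item[(a)] For $s\in[\frac12,1]$ and $z\in\mathcal Z$,
\[
s(p^2+\F_z)+(\bu_K-u_K)(x)\ge s^{-3}E_*-C_KL^{-1}(1+p^2+\F_z).
\]
\item[(b)] $\liminf_{\ve\to0}\inf\operatorname{spec}(H-v\cdot\mathbb P)\ge E_v$.
\item[(c)] For each $\eta>0$ there is $\eta'>0$ such that, for small $\ve$ and normalized $\Psi$,
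\[
\la H-v\cdot\mathbb P\ra_\Psi\le E_v+\eta'\quad\Longrightarrow\quad\big|\la\mathcal O^{\rm pol}(\bz)\ra_\Psi-\la\psi_v,\mathcal O^{\rm pol}(z_v)\psi_v\ra\big|\le\eta .
\]
\end{itemize}
\end{corollary}

\begin{proof}
For $z=0$, part (a) follows from the lemma and scaling of the Pekar problem. A Weyl shift gives it for $\varphi_z\in L^2$, and continuity in $z$ gives the general case.

If $\la H-v\cdot\mathbb P\ra_\Psi\le0$, then $\Phi=U_K\Psi$ is bounded in $\mathcal Q$ by \eqref{eq:apriori}. The lemma and \eqref{eq:R} give $\mathbb E\,\mathcal E_v(\psi,\tilde u)\le\la H-v\cdot\mathbb P\ra_\Psi+o(1)$, which proves (b).

The function $\la\psi,\mathcal O^{\rm pol}(u)\psi\ra$ is bounded, continuous, and invariant under phases and joint translations. So (c) follows from Markov's inequality, Lemma~\ref{lem:tw} and \eqref{eq:R}.
\end{proof}

\section{Absence of embedded eigenvalues}\label{sec:spec}

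Let $G(\zeta)$ be convolution with $e^{-\zeta|y|}/(4\pi|y|)$. For $\Re\zeta>-\beta$ this is an analytic family of compact operators $Y^0\to X$. The following result says that every linear oscillation of the polaron radiates.

\begin{proposition}\label{prop:emb}
For real $\lambda\ne0$, the operator $1-G(i\lambda)M$ is injective on $X$.
\end{proposition}

In this section we drop the stars and regard $\psi,\rho,u$ as functions of $r=|y|$. We write $e=e(u_*)=-\kappa^2$ and
\[
\alpha=-\frac{r\psi'}\psi,\qquad m=\frac{u'}r=\int_0^1s^2\rho(sr)\,ds,\qquad V=\frac{2\alpha'}r,\qquad \mathsf L=\frac1{r^4\rho}\,\partial_r\,r^4\rho\,\partial_r .
\]
The function $m$ is strictly decreasing. Since $u\to0$ at infinity, standard ODE asymptotics give $\alpha/r\to\kappa$. The ground state equation reads
\begin{equation}\label{eq:ric}
r\alpha'+\alpha-\alpha^2=r^2(e-u).
\end{equation}

\begin{lemma}\label{lem:shape}
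For all $r>0$,
\[
\text{\rm(a) } r\alpha'\le2\alpha,\quad\text{\rm(b) }\frac m\rho\ge\frac13+\frac{2\alpha}{15}+\frac{4\alpha^2}{105},\quad\text{\rm(c) }V^2-\mathsf LV=2(\rho+m),\quad\text{\rm(d) }V\ge\frac9{40}r^2\rho .
\]
\end{lemma}

\begin{proof}
(a) Let $\gamma=\alpha/r^2\ge0$. Dividing \eqref{eq:ric} by $r^2$ and differentiating gives
\[
(r^4\rho\gamma')'=r^4\rho\,(2\gamma^2-m).
\]
Suppose $(r_1,r_2)$ is a maximal interval on which $\gamma'>0$. On it $2\gamma^2-m$ increases strictly. Since $r^4\rho\gamma'$ vanishes at $r_1$ and is positive afterwards, $2\gamma^2-m>0$ on the whole interval. Thus $r^4\rho\gamma'$ increases and $r_2=\infty$. This contradicts $\gamma\to0$. So $\gamma'\le0$, which is (a).

(b) By (a), $\rho(sr)/\rho(r)=\exp(2\int_{sr}^rt\gamma(t)\,dt)\ge e^{\alpha(r)(1-s^2)}$ for $s\le1$. Insert the first three terms of the exponential series into the formula for $m$.

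(c) Differentiating \eqref{eq:ric} gives
\begin{equation}\label{eq:V}
rV'+(3-2\alpha)V=4(e-u)-2ru' .
\end{equation}
Since $\Delta u=\rho$, the derivative of the right side is $-2r(\rho+m)$. The derivative of the left side is $r(\mathsf LV-V^2)$.

(d) By \eqref{eq:V}, $(r^3\rho V)'$ is $r^2\rho$ times a strictly decreasing function with limit $4e<0$. Also $r^3\rho V$ vanishes at $0$ and at $\infty$. Hence $V>0$ on $[0,\infty)$, and $rV$ has a positive limit at infinity. Consequently $V/(r^2\rho)$ has a positive minimum $c$ at an interior point. At that point $V^2=2c\rho\,r\alpha'$ and
\[
\mathsf LV\ge c\,\mathsf L(r^2\rho)=c\rho\big[(2-2\alpha)(5-4\alpha)-2r\alpha'\big].
\]
By (a), (b) and (c),
\[
\tfrac83\le2\Big(1+\frac m\rho\Big)\le c\,(-8\alpha^2+26\alpha-10)\le\tfrac{89}8c .
\]
So $c\ge\frac{64}{267}>\frac9{40}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:emb}]
Let $w=G(i\lambda)Mw$ and $\sigma=-Mw\in Y^2$. Then $(\Delta+\lambda^2)w=\sigma$. The number $\la\sigma,G(i\lambda)\sigma\ra=\la Mw,w\ra$ is real, so $\widehat\sigma$ vanishes on the sphere $|k|=|\lambda|$. Hence $\bar w$ is a solution too. By rotation invariance, we may assume that $w$ is a real radial function times a real spherical harmonic of degree $\ell$. We keep the same letters for the radial parts, and put $\Lambda=\ell(\ell+1)$ and $W=rw$.

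Because $\widehat\sigma$ vanishes on the sphere, the partial wave kernel of $G(i\lambda)$ gives
\begin{equation}\label{eq:volt}
W(r)=\int_r^\infty N(r,s)\,s\sigma(s)\,ds .
\end{equation}
Here $N(r,\cdot)$ solves $N''+(\lambda^2-\Lambda s^{-2})N=0$ with data $(0,1)$ at $s=r$. Both $N$ and $\partial_rN$ are bounded for $s\ge r\ge1$, and $N(r,r+s)\to\lambda^{-1}\sin\lambda s$ as $r\to\infty$. In particular $w$ and $w'$ decay exponentially.

Define $f$ by $\sigma=2\rho f$. As functions on $\R^3$, $w$ and $f$ are smooth, $\psi f\in H^2$, and
\begin{equation}\label{eq:f}
\operatorname{div}(\rho\nabla f)=\rho\,(w-\la\rho,w\ra),\qquad\textstyle\int\sigma=0 .
\end{equation}

\noindent\textit{The case $\ell\ge1$.} Here \eqref{eq:f} becomes
\begin{equation}\label{eq:fl}
-r^2\rho f'=\int_r^\infty(\Lambda f+s^2w)\rho\,ds .
\end{equation}
We have $r^2|w|\le C$. Testing the equation with $(\pm f-C/\Lambda)_+$ shows that $f$ is bounded. Let $f^*(r)=\sup_{s\ge r}|f(s)|$. For large $r$, \eqref{eq:volt} and \eqref{eq:fl} give $|w|\le C\rho f^*$ and $|f'|\le Cr^{-2}f^*$. So $f(\infty)$ exists. If it is zero, then $f^*\le Cf^*/r$. In that case $f$ and $w$ vanish for large $r$, and hence everywhere by uniqueness for ODEs.

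Suppose instead that $f(\infty)=1$, and let $Z=r\rho f$. Then $Z'/Z\to-2\kappa$, and \eqref{eq:volt} gives $W/Z\to2/(4\kappa^2+\lambda^2)>0$. Let $(r_0,\infty)$ be the maximal interval on which $Z>0$ and $Z'<0$. Since $Z(0)=0$, we have $r_0>0$, $Z(r_0)>0$ and $Z'(r_0)=0$.

We claim that $W>0$ on $(r_0,\infty)$. Otherwise let $r_1>r_0$ be its largest zero, and set
\[
I=W'^2+(\lambda^2-\Lambda r^{-2})W^2-4ZW,\qquad\text{so that}\qquad I'=2\Lambda r^{-3}W^2-4Z'W .
\]
Then $I'>0$ on $(r_1,\infty)$, while $I(r_1)\ge0=I(\infty)$. This proves the claim.

By \eqref{eq:fl}, $f'(r_0)<0$. At $r_0$ we thus have $rf'/f=2\alpha-1<0$. The equation for $f$ gives $r^2f''/f\ge(2-2\alpha)(1-2\alpha)+2$ there. By Lemma~\ref{lem:shape}(a),
\[
r^2(\ln Z)''=-1-2(r\alpha'-\alpha)+r^2f''/f-(1-2\alpha)^2\ge2-4\alpha>0\qquad\text{at }r_0 .
\]
So $Z'>0$ just to the right of $r_0$, a contradiction.\medskip

\noindent\textit{The case $\ell=0$.} We work in $L^2(r^2dr)$, where $A=r\partial_r+\frac32$ is antisymmetric. Define $J$ and $j$ by
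\[
J=r\rho\,j=r^{-2}\int_0^rs^2\sigma\,ds=-r^{-2}\int_r^\infty s^2\sigma\,ds .
\]
By \eqref{eq:f}, $f'$ is bounded. Hence $j,j',j''$ grow at most polynomially, and they are regular at $0$. No boundary terms arise below.

Pairing $(\Delta+\lambda^2)w=\sigma$ with $Aw$ eliminates $\lambda$. Since $(Aw)'=(A+1)w'$, we get the virial identity $\|w'\|^2=\la w',(1-A)J\ra$. Expanding $\|w'-\frac12(3-A)J\|^2\ge0$ then gives
\begin{equation}\label{eq:upper}
\la w',J\ra\le\tfrac98\|J\|^2+\tfrac18\|AJ\|^2 .
\end{equation}
We show that this forces $J=0$.

First, $2f=rj'+(3-2\alpha)j$, so $2f'=r(\mathsf Lj-Vj)$. By \eqref{eq:f} and Lemma~\ref{lem:shape}(c),
\begin{equation}\label{eq:lower}
\la w',J\ra=-\la w,\sigma\ra=2\int r^2\rho f'^2\,dr=\int r^4\rho\Big[\tfrac12(\mathsf Lj)^2+Vj'^2+(\rho+m)j^2\Big]dr .
\end{equation}
Next, $AJ=r\rho\,(rj'+Pj)$ with $P=\frac52-2\alpha$. Subtracting $\frac35\int(r^5\rho^2Pj^2)'\,dr=0$ gives
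\begin{align*}
\|AJ\|^2&=\int r^4\rho^2\Big[r^2j'^2+\tfrac45Prj'j-\tfrac15P^2j^2+\tfrac65r\alpha'j^2\Big]dr\\
&\le\int r^4\rho^2\Big[\tfrac95r^2j'^2+\tfrac{12}5\alpha j^2\Big]dr .
\end{align*}
Insert this and \eqref{eq:lower} into \eqref{eq:upper}. The terms with $j'^2$ have the right sign by Lemma~\ref{lem:shape}(d). By Lemma~\ref{lem:shape}(b), we are left with
\[
\int r^4\rho^2\Big[\frac5{24}-\frac\alpha6+\frac{4\alpha^2}{105}\Big]j^2\,dr\le0 .
\]
The bracket has discriminant $\frac1{36}-\frac2{63}<0$, so it is positive. Hence $j=0$, $\sigma=0$ and $w=0$.
\end{proof}

\section{Proof of asymptotic stability}\label{sec:stab}

\subsection{Modulation}

Let $\eta>0$ be small, and choose $\delta$ small in terms of $\eta$. The implicit function theorem gives a $C^1$ path $c(t)$ with
\[
u(t,\cdot+c(t))\in\Sigma,\qquad\|z(t,\cdot+c(t))-z_*\|\le\eta,\qquad|\dot c|\le\eta .
\]
We may assume $c(0)=0$. For $t<0$ we redefine $c(t)=0$ and $u(t)=u_*$. Let $q_0$ solve $(1+\partial_t)^2q_0=c$ and vanish for $t<0$. Put $v=\dot q_0$ and $b=\dot v$. Then
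\[
c=q_0+2v+b,\qquad|v|\le\eta,\qquad|b|+|\dot b|\le C\eta .
\]
With $T_af=f(\cdot+a)$, define
\[
w(t)=T_{c(t)}u(t)-u_{v(t)},\qquad\sigma(t)=T_{c(t)}\rho_{u(t)}-\rho_{v(t)} .
\]
Both vanish for $t<0$. The function $w$ is bounded with values in $X_0=\{w\in X:\la w,\nabla\rho_*\ra=0\}$. Since $M_u$ is smooth in $u$, and $\rho_v$ is smooth and even in $v$,
\begin{equation}\label{eq:lin}
\|\sigma+Mw\|_{Y^2}\le C\eta\|w\|_X,\qquad\|\rho_{v(t)}-\rho_{v(s)}\|_{Y^2}\le C\eta|v(t)-v(s)| .
\end{equation}

\begin{lemma}\label{lem:L2}
If $\eta$ is small, then $w\in L^2(\R_+;X)$ and $b\in L^2(\R_+)$.
\end{lemma}

\begin{proof}
\textit{The incoming wave.} Let $F(t,y)$ be the first component of $S(t)(z(0)-z_*)$ at $y+c(t)$, for $t\ge0$. Let $\varphi$ be the amplitude of $z(0)-z_*$. In polar coordinates,
\[
F(t,y)=2c_0\Re\int_{\mathbb S^2}F_n(t-n\cdot c(t)-n\cdot y)\,dn,\qquad F_n(s)=\int_0^\infty k^{3/2}\varphi(kn)e^{-iks}\,dk .
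\]
By Plancherel, $\int\|F_n\|_2^2\,dn<\infty$. As $|\dot c|\le\frac12$, we get $\sup_y\|F(\cdot,y)\|_{L^2_t}<\infty$. This is a reversed Strichartz estimate, compare \cite{BG}. In particular $F\in L^2(\R_+;X)$.

\textit{A delay equation.} Let $\mathcal S_\tau=\sin(\tau|\nabla|)/|\nabla|$. It is convolution with a measure of mass $\tau$ on the sphere of radius $\tau$. Hence $\|\mathcal S_\tau\|_{Y^0\to X}\le C\tau e^{-\beta\tau}$, and its Laplace transform is $G(\zeta)$. Duhamel's formula gives
\[
T_{c(t)}u(t)=F(t)-\int_0^\infty\mathcal S_\tau T_{c(t)-c(t-\tau)}\big(\rho_{v(t-\tau)}+\sigma(t-\tau)\big)\,d\tau .
\]
The soliton satisfies $u_v=-\int_0^\infty\mathcal S_\tau T_{\tau v}\rho_v\,d\tau$. Set
\[
\xi(t,\tau)=c(t)-c(t-\tau)-\tau v(t)=b(t)-b(t-\tau)+\int_0^\tau(2-\tau+s)\,b(t-s)\,ds .
\]
Subtracting the two formulas, we obtain
\begin{equation}\label{eq:delay}
w(t)-\int_0^\infty\mathcal S_\tau\big(Mw(t-\tau)-\xi(t,\tau)\cdot\nabla\rho_*\big)\,d\tau=F(t)+r(t).
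\end{equation}
All translations that enter the remainder $r$ have length at most $3\eta\tau$. We use \eqref{eq:lin} and the bound $\|(T_a-1)f\|_{Y^0}\le C|a|e^{\beta|a|}\|f\|_{Y^1}$ to get
\[
\|r(t)\|_X\le C\eta\int_0^\infty e^{-\beta\tau/2}\Big(\|w(t-\tau)\|_X+|\xi(t,\tau)|+|v(t)-v(t-\tau)|\Big)d\tau .
\]
By Young's inequality, uniformly in $\gamma>0$,
\begin{equation}\label{eq:rem}
\|e^{-\gamma t}r\|_{L^2_tX}\le C\eta\,\|e^{-\gamma t}(w,b)\|_{L^2_t(X\times\R^3)}<\infty .
\end{equation}

\textit{The symbol.} Denote Laplace transforms by a tilde. Then $\tilde\xi=(1-e^{-\zeta\tau})(1+\zeta)^2\zeta^{-2}\tilde b-\tau\tilde v$. Moreover, $\int\tau\mathcal S_\tau\nabla\rho_*\,d\tau=(4\pi)^{-1}\int\nabla\rho_*=0$. So the left side of \eqref{eq:delay} has transform $\mathcal A(\zeta)(\tilde w,\tilde b)$, where
\[
\mathcal A(\zeta)(w,b)=(1-G(\zeta)M)w+(1+\zeta)^2\,b\cdot\mathcal B(\zeta),\qquad\mathcal B(\zeta)=\zeta^{-2}(G(0)-G(\zeta))\nabla\rho_* .
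\]
The function $\mathcal B$ is analytic at $0$ because $\int\nabla\rho_*=0$. We claim that $\mathcal A(\zeta):X_0\times\mathbb C^3\to X$ is bounded below, uniformly in a strip $0\le\Re\zeta\le\gamma_0$.

For $\zeta\in i\R\setminus\{0\}$, the identity $M\nabla u_*=-\nabla\rho_*$ gives
\[
\mathcal A(\zeta)(w,b)=(1-G(\zeta)M)\big(w-(1+\zeta)^2\zeta^{-2}b\cdot\nabla u_*\big).
\]
The span of the $\partial_ju_*$ is complementary to $X_0$. So $\mathcal A(\zeta)$ is injective by Proposition~\ref{prop:emb}.

If $\mathcal A(0)(w,b)=0$, pair this equation with $\nabla\rho_*$. The term with $w$ drops out, and the matrix $\la\partial_i\rho_*,\mathcal B_j(0)\ra=\la\partial_iu_*,\partial_ju_*\ra$ is positive definite. Thus $b=0$. Then $w=G(0)Mw\in\dot H^1$, and $w=0$ by Lemma~\ref{lem:ker}.

Since $G(\zeta)M$ is compact, $\mathcal A(\zeta)$ is bounded below at each point of $i\R$, and therefore near each such point. Finally, $G(\zeta)=\zeta^{-2}(1+G(\zeta)\Delta)$ on $Y^2$. So as $|\zeta|\to\infty$ with $\Re\zeta\ge0$, $\mathcal A(\zeta)$ converges in norm to the isomorphism $(w,b)\mapsto w-b\cdot\nabla u_*$. This proves the claim.

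Apply Plancherel's theorem to \eqref{eq:delay} on the line $\Re\zeta=\gamma$, and absorb \eqref{eq:rem}. This gives $\|e^{-\gamma t}(w,b)\|_{L^2_t}\le C\|F\|_{L^2_tX}$. Now let $\gamma\to0$.
\end{proof}

\subsection{Conclusion of the proof}

Write $T_{q_0(t)}\rho_{u(t)}=\nu(t)+\sigma_1(t)$, where $\nu=T_{-2v}\rho_v$. By Lemma~\ref{lem:L2} and \eqref{eq:lin}, $\sigma_1\in L^2_tY^1$ and $\dot\nu\in L^2_tY^0$. Put $q=q_0+2v$. The amplitude of $z_v$ at the point $kn$, with $k>0$ and $n\in\mathbb S^2$, is
\[
-c_0k^{-3/2}\,\widehat{\rho_v}(kn)/(1-n\cdot v).
\]
Let $\phi(t)$ be the amplitude of $S(-t)\big(z(t)-z_{v(t)}(\cdot-q(t))\big)$. The amplitude of $z(t)$ solves $i\dot\varphi=k\varphi+c_0k^{-1/2}\widehat{\rho_{u}}$, and therefore
\[
k^{3/2}\partial_t\phi(t,kn)=c_0\,e^{ik(t-n\cdot q_0(t))}\,\widehat{g_n}(t,kn),\qquad g_n=\partial_t\frac\nu{1-n\cdot v}-n\cdot\nabla\sigma_1 .
\]
Integrate over $t\in(t_1,t_2)$. Use Minkowski's inequality in the integral defining $\widehat{g_n}$, and Plancherel's theorem in the variable $t-n\cdot q_0(t)$. This gives
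\[
\big\||k|^{1/2}(\phi(t_2)-\phi(t_1))\big\|_2\le C\sup_n\int\|g_n(\cdot,y)\|_{L^2(t_1,t_2)}\,dy\le C\sup_n\|g_n\|_{L^2((t_1,t_2);Y^0)} .
\]
The right side tends to zero as $t_1,t_2\to\infty$. So there is $z_+\in\mathcal Z$ with
\[
\|z(t)-z_{v(t)}(\cdot-q(t))-S(t)z_+\|\to0 .
\]
By dispersive decay on $\mathcal D$ and density, arbitrary translates of $S(t)z_+$ tend weakly to zero, and its first component tends to zero in $L^6$. Conservation of momentum thus gives $\mathcal P(z_{v(t)})\to\mathcal P(z(0))-\mathcal P(z_+)$.

The map $v\mapsto\mathcal P(z_v)=\int(v\cdot\nabla u_v)\nabla u_v$ has an invertible derivative at $0$. So $v(t)$ converges to some $v_+$. Also $b\to0$, because $b\in L^2$ and $\dot b$ is bounded. Hence $\dot q=v+2b\to v_+$. This proves \eqref{eq:res}. Letting $t\to\infty$ in $E$ and $\mathcal P$ gives \eqref{eq:balance}, and Theorem~\ref{thm:cl} is proved.\qed

\section{The semiclassical limit on bounded time intervals}\label{sec:fin}

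We take $\delta$ so small that $e(u(t))\le2E_*$ for all $t$. We abbreviate $\psi=\psi_{u(t)}$, $\rho=\psi^2$, $P=|\psi\ra\la\psi|$ and $Q=1-P$.

\begin{proposition}\label{prop:fin}
Let $\Psi$ be prepared at $z(0)$, where $E(z(0))<E_*+\delta$. Then for all $T>0$ and $E'>E(z(0))$, as $\ve\to0$,
\[
\sup_{0\le t\le T}\big(\|Q\Psi_t\|^2+\la\F_{z(t)}\ra_{\Psi_t}\big)\to0,\qquad\big\|(1+|H|)^{1/2}\mathbf 1(H>E')\Psi\big\|\to0 .
\]
\end{proposition}

\begin{proof}
Constants may depend on $T$. By \eqref{eq:apriori}, $\Phi=U_K\Psi_t$ is bounded in $\mathcal Q$. Sobolev norms of states refer to the variable $x$. Let
\[
h=h_{u(t)}-e(u(t)),\quad w=\bu_K-u_K(t),\quad\F_t=\F_{z_K(t)},\quad\tn\cdot=\tn\cdot_{z_K(t)},\quad D(t)=\|Q\Phi\|_{H^1}^2+\tn\Phi^2 .
\]
By \eqref{eq:dress} and \eqref{eq:R}, up to a form of norm $o(1)$ on $\mathcal Q$,
\begin{equation}\label{eq:expand}
U_KHU_K^*-E(z(0))=h+w(x)+\F_t+\la z_K,\bz-z_K\ra .
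\end{equation}
We estimate $D$ by means of the modulated energy
\[
\mathcal H=h+w(x)-\la\rho,w\ra+\F_t .
\]

\textit{Local bounds.} Fix $\eta>0$, a ball, and a compact subset of $H^1$. There is a finite sum $\mathcal T=C\sum_iw_n(y_i)^2$, with $C,n,y_i$ independent of $K$ and $\ve$, such that
\begin{align}
\|w(x)\,\chi\otimes\xi\|_{H^{-1}}^2&\le\eta\tn\xi^2+\la\mathcal T\ra_\xi,\label{eq:loc1}\\
|\la w(x)\ra_{\Phi'}|&\le\eta\big(\|\Phi'\|_{H^1}^2+\tn{\Phi'}^2\big)+\la\mathcal T\ra_{\Phi'}\label{eq:loc2}
\end{align}
for $\chi$ in the compact set, $\xi\in\mathcal F$, and $\Phi'$ supported in the ball.

Indeed, the commutator term in \eqref{eq:LY} is small for large $n$. The part of $\chi$ outside a large ball then contributes little to $w_n(x)\chi\otimes\xi$. For $x$ in a ball, the functionals $u\mapsto u_n(x)$ form a compact set. A finite net and \eqref{eq:B} therefore give $w_n(x)^2\le2\sum_iw_n(y_i)^2+\eta'(\F_t+\ve^2K)$ there, for any prescribed $\eta'>0$. This proves both bounds.

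The Heisenberg derivative of $w_n(y_i)$ is $(\dot\bu-\dot u)_n(y_i)$. So \eqref{eq:B} also gives
\begin{equation}\label{eq:T}
\mathcal T\le C(\F_t+\ve^2K),\qquad\Big|\frac d{dt}\la\mathcal T\ra_\Phi\Big|\le CD .
\end{equation}

\textit{Coercivity.} For each $\eta>0$ there is a $\mathcal T$ such that, for large $K$ and then small $\ve$,
\begin{equation}\label{eq:ims}
\tfrac9{10}(h+\F_t)+w(x)-\la\rho,w\ra+\mathcal T\ge-\eta(1+p^2+\F_t).
\end{equation}
The term $\la\rho,w\ra$ is controlled by \eqref{eq:loc1} with $\chi=\psi$. For the rest, use IMS localization at a large radius. Inside, use $h\ge0$ and \eqref{eq:loc2}. Outside, $u(t)$ is small in $L^6$, and Corollary~\ref{cor:static}(a) applies, because
\[
-\tfrac9{10}e(u(t))+(\tfrac{10}9)^3E_*>0 .
\]

The spectral gap gives $QhQ\ge cQ(1+p^2)Q$. So \eqref{eq:ims} implies $Q(\mathcal H+\mathcal T)Q\ge cQ(1+p^2+\F_t)Q$. We also have $P\mathcal HP=P\F_tP$. The off-diagonal part $Q\mathcal HP=Qw(x)P$ is controlled by \eqref{eq:loc1}. After enlarging $\mathcal T$,
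\begin{equation}\label{eq:coer}
\la\mathcal H+\mathcal T\ra_\Phi\ge cD-o(1).
\end{equation}

\textit{Evolution.} Let $\bar w=\la w\ra_\Phi$, and let $\bar\rho$ be the particle density of $\Phi$. Then $(\partial_t^2-\Delta)\bar w=-(\bar\rho-\rho)_K$. By \eqref{eq:expand}, \eqref{eq:prep} and conservation of energy,
\[
\la\mathcal H\ra_\Phi=-I(t)+o(1),\qquad I(t)=\la z_K,(\bar w,\partial_t\bar w)\ra+\la\rho,\bar w\ra .
\]
By \eqref{eq:prep}, both $I$ and $\la\mathcal T\ra_\Phi$ are $o(1)$ at $t=0$. Put $\chi=R_u\dot u\psi$, so that $\dot\rho=-2\psi\chi$. Since $\bar\rho$ is bounded in $L^2$,
\begin{equation}\label{eq:Idot}
-\dot I=\la\dot u_K,\bar\rho-\rho\ra+2\la\psi\chi,\bar w\ra=2\Re\la P\Phi,\dot u\,Q\Phi\ra+2\la\psi\chi,\bar w\ra+O(D)+o(1).
\end{equation}

The two explicit terms cancel after integration in time, by the commutator argument of adiabatic theory. Let $\Xi=|\psi\ra\la\chi|$, which commutes with the field. We have $[h,\Xi]=-P\dot uQ$. Write $\Xi\Phi=\psi\otimes\xi'$ and $P\Phi=\psi\otimes\xi$. Since $\chi\perp\psi$, we have $\|\xi'\|+\tn{\xi'}+\tn\xi\le CD^{1/2}$. Splitting $\Phi=P\Phi+Q\Phi$ and using \eqref{eq:loc1} and \eqref{eq:T} gives
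\[
\la\Phi,w(x)\,\psi\otimes\xi'\ra=O(D),\qquad\la\chi\otimes\xi,w(x)\Phi\ra=\la\psi\chi,\bar w\ra+O(D).
\]
So \eqref{eq:Idot} becomes
\[
-\dot I=-2\Re\la[U_KHU_K^*,\Xi]\ra_\Phi+O(D)+o(1).
\]
If $\chi$ is $C^1$ in time with values in $H^1$, then
\[
i\la[U_KHU_K^*,\Xi]\ra_\Phi=\ve^2\Big(\frac d{dt}\la\Xi\ra_\Phi-\la\dot\Xi\ra_\Phi\Big),
\]
and the time integral of this expression is $O(\ve^2)$. Our $\chi$ is continuous in $H^1$, so by uniform approximation the integral is $o(1)$.

With \eqref{eq:T} and \eqref{eq:coer} we obtain $D(t)\le C\int_0^tD+o(1)$. Gr\"onwall's inequality gives $\sup_{[0,T]}D=o(1)$. Undoing the dressing proves the first assertion.

At $t=0$, each term on the right of \eqref{eq:expand} maps $\Phi$ to a vector of norm $O(D^{1/2})$ in the dual of $\mathcal Q$. For $w(x)P\Phi$ use \eqref{eq:loc1}, for $w(x)Q\Phi$ use \eqref{eq:LY}, and for the last term use \eqref{eq:B}. Hence $\|(1+|H|)^{-1/2}(H-E(z(0)))\Psi\|\to0$. The second assertion follows by the spectral theorem.
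\end{proof}

\section{The maximal velocity estimate}\label{sec:prop}

We write $\operatorname{Prob}_t$ for probabilities in the state $\Psi_t$.

\begin{proposition}\label{prop:vel}
There are $\delta_1,\ve_0,C>0$ such that the following holds. For $\ve\le\ve_0$, $T\ge1$ and every normalized $\Psi\in\operatorname{Ran}\mathbf 1(H\le E_*+\delta_1)$,
\[
\int_T^\infty\operatorname{Prob}_t\big(t/2\le|x|\le2t\big)\,\frac{dt}t\le C\operatorname{Prob}_T\big(|x|\ge T/5\big)+CT^{-1/2}.
\]
\end{proposition}

The velocity of the particle is formally $2p/\ve^2$, so $|x|$ is not a useful propagation observable. We replace it by the distance of the potential well from the origin. Apart from exponentially unlikely configurations, this distance does not change when $x$ moves.

\subsection{Functions of the position and the field}

Choose a real $g_0$ with $\widehat{g_0}\in C_c^\infty$ such that $b_*=g_0*u_*$ satisfies $b_*(0)=-8$. Choose $R_0\ge2$ such that $b_*(y)>-1$ for $|y|\ge R_0/2$. Choose a lattice $\mathbb L$ so fine that every translate of $b_*$ takes a value $\le-7$ on $\mathbb L$. Let $b(y)=g_0*\bu(y)$ for $y\in\mathbb L$. Any finitely many of these variables have a non-degenerate Gaussian law under $\mu$.

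We consider real functions $j(x,b)$ that are Lipschitz in $x$ and in the supremum norm of $b$. We assume that for bounded $x$ they depend on only finitely many $b(y)$. For such $j$ we set
\[
\partial j=\sum_y\frac{\partial j}{\partial b(y)}\,g_0(y-\cdot),\qquad\Gamma(j)=|\nabla_xj|^2+\tfrac12\ve^4\|\partial j\|_2^2,\qquad\mathcal J_\Psi(j)=\la i[H,j]\ra_\Psi .
\]
For large $K$, the function $j$ commutes with $U_K$. Moreover $[p,j]=-i\nabla_xj$ and $[a_k,j]=\ve c_0|k|^{-1/2}\widehat{\partial j}(k)$. In $\mathcal R_K$, only the factor $p$ fails to commute with $j$, and it occurs linearly. The product rule in \eqref{eq:dress} thus gives, for bounded $j$,
\begin{align}
\la H\ra_{j\Psi}&=\Re\la j^2\Psi,H\Psi\ra+\la\Gamma(j)\ra_\Psi,\label{eq:IMS}\\
\la H\ra_{e^{isj}\Psi}&=\la H\ra_\Psi+s\mathcal J_\Psi(j)+s^2\la\Gamma(j)\ra_\Psi,\label{eq:boost}\\
\|(1+|H|)^{-1/2}[H,j](1+|H|)^{-1/2}\|&\le C\|\Gamma(j)\|_\infty^{1/2}.\label{eq:comm}
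\end{align}
The last two relations involve only derivatives of $j$, and they hold for unbounded $j$ as well. The current $\mathcal J$ obeys the chain rule $\mathcal J_\Psi(F(j))=\mathcal J_{\theta(j)\Psi}(j)$ when $F'=\theta^2$.

Let $E_0=\inf\operatorname{spec}H$. Since $H-E_0\ge0$, the discriminant in \eqref{eq:boost} gives
\begin{equation}\label{eq:CS}
|\mathcal J_\Psi(j)|^2\le4\,\la H-E_0\ra_\Psi\,\la\Gamma(j)\ra_\Psi .
\end{equation}
Adding $v\cdot\mathbb P$, a linear field term, or a function of $x$ to $H$ does not change the term of order $s^2$ in \eqref{eq:boost}. For $\mathbb P_f$, this is because $|\widehat{\partial j}|$ is even. So \eqref{eq:CS} holds for these operators too, with $E_0$ replaced by the bottom of their spectrum.

\subsection{Locating the well}

Let $d=\max(d_1,d_2)$, where, with $y,y'\in\mathbb L$,
\begin{align*}
d_1&=\min\Big\{L,\ \min_y\big[(|x-y|-R_0)_++\ve^{-1}(b(y)+6)_+\big]\Big\},\\
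d_2&=\max_{|y-y'|>R_0}\Big(\min\big\{L,\ -\ve^{-1}(b(y)+2),\ -\ve^{-1}(b(y')+2),\ 10L-|x-y|,\ 10L-|x-y'|\big\}\Big)_+ .
\end{align*}
Thus $d_1$ detects the absence of a well near $x$, and $d_2$ detects two wells. We have $0\le d\le L$, and $\Gamma(d)\le2$ for small $\ve$.

\begin{lemma}\label{lem:agmon}
There are $c_1,\kappa>0$ such that $\|e^{\kappa d}\,\mathbf 1(H\le E_*+c_1)\|\le2$ for small $\ve$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tw} we can choose $c_1$ with the following property. If $\mathcal E_0(\psi,u)\le E_*+4c_1$, there is $y_*$ such that $\|g_0*u-b_*(\cdot-y_*)\|_\infty\le1$ and $\psi$ has positive mass in the ball $|x-y_*|<R_0/2$. On this ball, $d(x,g_0*u)=0$.

Suppose that a normalized $\Psi$ vanishes on $\{d=0\}$. Then the pair that Lemma~\ref{lem:red} assigns to $U_K\Psi$ has $\mathcal E_0(\psi,\tilde u)>E_*+4c_1$ almost surely. By \eqref{eq:R} and \eqref{eq:apriori}, with $K$ large and then $\ve$ small, it follows that $\la H\ra_\Psi\ge E_*+3c_1$.

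Let $\Pi=\mathbf 1(H\le E_*+c_1)$, $j=e^{\kappa d}-1$ and $m=\|j\Pi\|$. Choose normalized $\Psi_n\in\operatorname{Ran}\Pi$ with $(\Pi j^2\Pi-m^2)\Psi_n\to0$. Since $j\Psi_n$ vanishes on $\{d=0\}$, \eqref{eq:IMS} gives in the limit
\[
(E_*+3c_1)m^2\le(E_*+c_1)m^2+2\kappa^2(1+m)^2 .
\]
For $\kappa^2=c_1/4$ this implies $m\le1$.
\end{proof}

With $\Theta(s)=2R_0(s+5)_++\ve^{-1}(s+4)_+$, we define
\[
\mathfrak r(x,b)=\min\Big\{|x|+3L,\ \min_{y\in\mathbb L}\big[\,|y|+\Theta(b(y))+2(|x-y|-2L)_+\big]\Big\}.
\]

\begin{lemma}\label{lem:r}
For small $\ve$ we have $\big|\mathfrak r-|x|\big|\le3d+2R_0$. Almost everywhere on $\{d<L\}$,
\[
\nabla_x\mathfrak r=0,\qquad\sum_y|\partial\mathfrak r/\partial b(y)|\le2R_0 .
\]
In particular, $\Gamma(\mathfrak r)\le C_1^2\ve^4+C\,\mathbf 1_{d=L}$, where $C_1$ depends only on $g_0$ and $R_0$.
\end{lemma}

\begin{proof}
A point $y$ whose bracket is at most $|x|+3L$ satisfies $|x-y|\le7L$ and $\Theta(b(y))\le5L$. Hence $b(y)\le-3$ for such a point. Moreover $|\mathfrak r-|x||\le3L$ everywhere, and $\mathfrak r$ has Lipschitz constants $2$ in $x$ and $C\ve^{-1}$ in $b$. This settles the case $d=L$.

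Let $d<L$. Since $d_1<L$, there is $y_0\in\mathbb L$ with $|x-y_0|\le d+R_0$ and $b(y_0)\le-5$. Its bracket equals $|y_0|<|x|+3L$. Let $y$ be any minimizer. Since $d_2<L$, we have $|y-y_0|\le R_0$. Comparing the two brackets gives $\Theta(b(y))\le R_0$. Hence
\[
b(y)\le-\tfrac92,\qquad|x-y|<2L,\qquad|y_0|-R_0\le\mathfrak r\le|y_0| .
\]
Near the given configuration, $\mathfrak r$ is therefore the minimum of finitely many functions of the form $|y|+2R_0(b(y)+5)_+$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:vel}}

Let $\delta_1\le c_1/2$, to be fixed below. By Corollary~\ref{cor:static}(b), $E_0\ge E_*-\delta_1$ for small $\ve$. Choose two smooth functions with values in $[0,1]$:
\begin{itemize}
\item $\chi$, supported in $|E-E_*|<2\delta_1$ and equal to $1$ on $|E-E_*|\le\delta_1$;
\item $\theta$, supported in $(\frac14,4)$ and equal to $1$ on $[\frac13,3]$.
\end{itemize}
Write $\theta_t=\theta(\mathfrak r/t)$ and $n(t)=\|\theta_t\Psi_t\|$.

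We have $\Gamma(\theta_t)\le Ct^{-2}$. So \eqref{eq:comm} and the Helffer--Sj\"ostrand formula give
\[
\theta_t\Psi_t=\chi(H)\theta_t\Psi_t+[\theta_t,\chi(H)]\Psi_t,\qquad\|(1+|H|)^{1/2}[\theta_t,\chi(H)]\|\le C/t .
\]
It follows that
\begin{equation}\label{eq:en}
\la H-E_0\ra_{\theta_t\Psi_t}^{1/2}\le\sqrt{3\delta_1}\,n(t)+C/t .
\end{equation}
Let $s=2e^{-\kappa L}$. By Lemma~\ref{lem:agmon}, $\|\mathbf 1_{d=L}\theta_t\Psi_t\|$ is bounded both by $s$ and by $s\,n(t)+C/t$. It is therefore at most $s\,n(t)+C(s/t)^{1/2}$. As $s$ is smaller than every power of $\ve$, Lemma~\ref{lem:r} gives, for small $\ve$,
\begin{equation}\label{eq:ga}
\ve^{-2}\la\Gamma(\mathfrak r)\ra_{\theta_t\Psi_t}^{1/2}\le(C_1+1)\,n(t)+t^{-1/2}.
\end{equation}

Fix $\delta_1$ such that $2\sqrt{3\delta_1}(C_1+1)\le\frac18$, and let $F(r)=\int_{-\infty}^r\theta^2$. By the chain rule, \eqref{eq:CS}, \eqref{eq:en} and \eqref{eq:ga},
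\[
\frac d{dt}\la F(\mathfrak r/t)\ra_{\Psi_t}=-\frac1t\la\mathfrak r/t\ra_{\theta_t\Psi_t}+\frac1{\ve^2t}\mathcal J_{\theta_t\Psi_t}(\mathfrak r)\le-\frac{n(t)^2}{8t}+Ct^{-3/2}.
\]
Integration gives
\[
\int_T^\infty n(t)^2\,\frac{dt}t\le C\operatorname{Prob}_T(\mathfrak r\ge T/4)+CT^{-1/2}.
\]
By Lemmas~\ref{lem:agmon} and~\ref{lem:r}, $\operatorname{Prob}_t(|\mathfrak r-|x||\ge t/20)\le Ce^{-ct}$. So $\mathfrak r$ can be replaced by $|x|$, and the proposition follows.\qed

\section{Proof of the uniform approximation}\label{sec:end}

Take $\delta\le\delta_1$ small enough for Theorem~\ref{thm:cl} and Proposition~\ref{prop:fin}, and write $v=v_+$. The observables are unitary. So we may replace $\Psi$ by any normalized family whose distance from it tends to zero.\medskip

\noindent\textit{Initial states.}
Choose $z^\ve\to z(0)$ in $\mathcal Z$ with $\varphi_{z^\ve}\in L^2$, and let $K=\ve^{-1}$. By \eqref{eq:dress} and \eqref{eq:R}, the states $U_K^*\big(\psi_{u(0)}\otimes W(\ve^{-1}\varphi_{z^\ve})\Omega\big)$ are prepared at $z(0)$. They differ from the undressed product states by $O(\ve)$ in norm. This reduces the last two assertions of Theorem~\ref{thm:qu} to the first.

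By Proposition~\ref{prop:fin}, projecting a prepared family onto $\{H\le E_*+\delta_1\}$ changes it by $o(1)$ in the form norm. We therefore assume that $\Psi$ is prepared and lies in this spectral subspace.

On bounded time intervals, \eqref{eq:main} follows from Proposition~\ref{prop:fin} and \eqref{eq:B}. By Theorem~\ref{thm:cl}, the three classical expectations converge as $t\to\infty$, to
\begin{equation}\label{eq:limits}
\la\psi_v,\mathcal O^{\rm pol}(z_v)\psi_v\ra,\qquad e^{i\la f,z_+\ra},\qquad e^{ia\cdot v}.
\end{equation}
Here we use that free waves decay in $L^6$ and that $\psi_u$ is continuous in $u\in L^6$. It remains to prove that the quantum expectations differ from \eqref{eq:limits} by quantities that vanish under
\[
\operatorname{LIM}:=\limsup_{T\to\infty}\ \limsup_{\ve\to0}\ \sup_{t\ge T}.
\]

\noindent\textit{The radiation.}
For $f\in\mathcal D$ let $f(t)=S(t)f=(f_1,f_2)$. By stationary phase, $|f_i(t,y)|\le C/t$ everywhere, and $|f_i(t,y)|\le C/t^2$ unless $t/2\le|y|\le2t$. For $F(s)=s$ and for $F(s)=e^{is}$, the Heisenberg equation is
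\[
\frac d{dt}\big\la F(\la f(t),\bz\ra)\big\ra_{\Psi_t}=-\big\la f_2(t,x)\,F'(\la f(t),\bz\ra)\big\ra_{\Psi_t}.
\]
By Proposition~\ref{prop:vel}, the total variation of this expectation on $[T,\infty)$ is at most
\[
C\operatorname{Prob}_T(|x|\ge T/5)+CT^{-1/2}.
\]
As $\ve\to0$, the probability tends to $\int_{|x|\ge T/5}\rho_{u(T)}$. This vanishes as $T\to\infty$, because $|v|<\frac15$. At time $T$, the expectation tends to $F(\la f(T),z(T)\ra)$, and $\la f(T),z(T)\ra\to\la f,z_+\ra$. Hence
\begin{equation}\label{eq:rad}
\operatorname{LIM}\Big|\big\la F(\la f(t),\bz\ra)\big\ra_{\Psi_t}-F(\la f,z_+\ra)\Big|=0 .
\end{equation}
This proves the claim for $\mathcal O^{\rm rad}$.\medskip

\noindent\textit{The polaron.}
Let $I_v$ be the operator on $\mathcal Z$ that multiplies amplitudes by $1-v\cdot k/|k|$. It preserves $\mathcal D$, commutes with $S(t)$, and satisfies $\frac12\la z,I_vz\ra=\frac12\|z\|^2-v\cdot\mathcal P(z)$. For $f\in\mathcal D$, let $W_t$ be the Weyl operator with $W_t\bz W_t^*=\bz-f(t)$. Then
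\begin{equation}\label{eq:shift}
H'(t):=W_t(H-v\cdot\mathbb P)W_t^*=H-v\cdot\mathbb P-f_1(t,x)-\la I_vf(t),\bz\ra+\tfrac12\la f,I_vf\ra .
\end{equation}

The expectation of $H-v\cdot\mathbb P$ is conserved. In the state $U_K\Psi$, the expectations of $\ve^2p$ and of $\F_{z(0)}$ tend to zero. So $\la\mathbb P\ra_\Psi\to\mathcal P(z(0))$. By \eqref{eq:prep} and \eqref{eq:balance},
\[
\la H-v\cdot\mathbb P\ra_\Psi\to E_v+\tfrac12\la z_+,I_vz_+\ra .
\]
Now apply \eqref{eq:rad} to $I_vf$, with $F(s)=s$. This gives
\begin{equation}\label{eq:excess}
\operatorname{LIM}\,\la H-v\cdot\mathbb P\ra_{W_t^*\Psi_t}\le E_v+\tfrac12\la z_+-f,I_v(z_+-f)\ra\le E_v+\|z_+-f\|^2 .
\end{equation}
Since $\mathcal D$ is dense, we can apply Corollary~\ref{cor:static}(c) to $W_t^*\Psi_t$ with arbitrarily small $\eta$. Conjugation by $W_t$ changes $\mathcal O^{\rm pol}(\bz)$ by $O(1/t)$ in norm. This proves the claim for $\mathcal O^{\rm pol}$.\medskip

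\noindent\textit{The velocity.}
We pass to the moving frame by setting $\tilde\Psi_t=e^{itv\cdot\mathbb P/\ve^2}\Psi_t$. This state evolves with $H-v\cdot\mathbb P$, and Lemma~\ref{lem:agmon} applies to it. Let $j=\min(\mathfrak r,s)$ with $s>0$. By Lemmas~\ref{lem:agmon} and~\ref{lem:r}, uniformly in $s$ and $t$,
\[
\la\Gamma(j)\ra_{\tilde\Psi_t}\le C\ve^4,\qquad\Big\la\sum_y|\partial j/\partial b(y)|\Big\ra_{\tilde\Psi_t}\le C .
\]
Use \eqref{eq:shift}, translated to the moving frame, to express $H-v\cdot\mathbb P$ through $H'(t)$. The commutator of the linear field term with $j$ is bounded by $C_f\,\ve^2t^{-1}\sum_y|\partial j/\partial b(y)|$. To the commutator with $H'(t)$ we apply \eqref{eq:CS}. Hence
\[
\Big|\frac d{dt}\la j\ra_{\tilde\Psi_t}\Big|\le C\Big(\la H-v\cdot\mathbb P\ra_{W_t^*\Psi_t}-\inf\operatorname{spec}(H-v\cdot\mathbb P)\Big)^{1/2}+\frac{C_f}t .
\]

Let $\eta>0$. By \eqref{eq:excess} and Corollary~\ref{cor:static}(b), we can choose $f$ and then $T$ so that the right side is at most $\eta$ for all $t\ge T$ and small $\ve$. Integrate from $T$ to $s$, and use $\la|\mathfrak r-|x||\ra_{\tilde\Psi_t}\le C$. For all $s\ge T$ this gives
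\[
\Big\la\min\Big(\frac{|x-vs|}s,1\Big)\Big\ra_{\Psi_s}\le\Big\la\min\Big(\frac{|x-vT|}s,1\Big)\Big\ra_{\Psi_T}+\eta+\frac Cs .
\]
By Proposition~\ref{prop:fin}, the particle density of $\Psi_T$ converges in $L^1$ to $\rho_{u(T)}$. So $\operatorname{LIM}$ of the left side, taken in the variable $s$, is at most $\eta$. As $\eta$ is arbitrary, the claim for $\mathcal O^{\rm vel}$ follows. This completes the proof of Theorem~\ref{thm:qu}.\qed\medskip

Corollary~\ref{cor} follows from \eqref{eq:main}, \eqref{eq:limits} and L\'evy's continuity theorem.

\end{document}
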